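\documentclass[10pt,a4paper,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{question}[thm]{Question}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Fix}{\mathrm{Fix}}

\title[Formality and exceptional holonomy]{Formality and exceptional holonomy:\\ a Massey product on a $\Spin(7)$ manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

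\begin{document}

\begin{abstract}
We construct a closed simply connected $8$-manifold with holonomy $\Spin(7)$ which is not formal. It resolves the quotient of a flat torus by a group of order $16$, and it carries a triple Massey product which is nontrivial in every characteristic other than $2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a closed simply connected manifold and $\Omega^*(M)$ its algebra of differential forms. One calls $M$ \emph{formal} if a zigzag of quasi-isomorphisms of commutative differential graded algebras connects $\Omega^*(M)$ to its cohomology. The cohomology ring then determines the real homotopy type, and all Massey products are trivial. In 1975, Deligne, Griffiths, Morgan and Sullivan discovered that a condition on the holonomy can force formality.

\begin{thm}[\cite{DGMS}]\label{thm:DGMS}
Closed K\"ahler manifolds are formal.
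\end{thm}

This covers the groups $\mathrm{U}(m)$, $\SU(m)$ and $\Sp(m)$ on Berger's list. Amann and Kapovitch~\cite{AK} proved the analogous statement for quaternionic K\"ahler manifolds of positive scalar curvature. Ever since Joyce constructed closed manifolds with the exceptional holonomy groups $G_2$ and $\Spin(7)$, see~\cite{Joyce96,Joyce}, it has been asked whether these are formal as well. Like a K\"ahler form, the parallel form on such a manifold has a hard Lefschetz property, and this suffices when $b_2$ is small.

\begin{thm}[\cite{Cavalcanti}]
A closed simply connected manifold with holonomy $G_2$ or $\Spin(7)$ and $b_2\le 2$ is formal.
\end{thm}

Complete obstructions to formality were described by Crowley and Nordstr\"om~\cite{CN} in dimension $7$ and by Nagy and Nordstr\"om~\cite{NN} in dimension $8$. Further positive results for $G_2$ can be found in~\cite{AT,FKLS}. The $G_2$ case was eventually decided in the negative by Mart\'in-Merch\'an.

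\begin{thm}[\cite{MM}]\label{thm:MM}
There is a closed simply connected manifold with holonomy $G_2$ which is not formal.
\end{thm}

The product of such a manifold with a circle is not simply connected and still has holonomy $G_2$. So one Ricci-flat holonomy group remains, for which we know of no earlier answer.

\begin{question}\label{q:main}
Is every closed manifold with holonomy $\Spin(7)$ formal?
\end{question}

{\bf Convention. }{\em Manifolds are oriented, and a top degree cohomology class on a closed connected manifold is identified with its value on the fundamental class. A Massey product is nontrivial if it does not contain $0$.}

\medskip

{\bf Results of this paper. }
The answer to Question~\ref{q:main} is no.

\begin{thm}\label{thm:main}
There exist a closed simply connected Riemannian $8$-manifold $M$ with holonomy group $\Spin(7)$ and classes $a,b,c\in H^2(M;\Z[\frac12])$ whose Massey product $\la a,b,c\ra$ is defined and nontrivial over every field of characteristic different from~$2$. In particular, $M$ is not formal.
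\end{thm}

The manifold is a resolution of $T/\Gamma$, where
\[
 T=\C^4/(\Z^4\oplus iD_4),\qquad D_4=\{y\in\Z^4\mid y_1+y_2+y_3+y_4\text{ is even}\},
\]
and $\Gamma$ is generated by the even sign changes of the coordinates and the involution
\begin{equation}\label{eq:rho}
 \rho(z_1,z_2,z_3,z_4)=(\bar z_2,\bar z_1,\bar z_3,\bar z_4)+\tfrac i2(1,1,1,1).
\end{equation}
Our obstruction survives pullback by maps of nonzero degree, which gives

\begin{cor}\label{cor:main}
Let $M'$ be a closed connected $8$-manifold which maps to $M$ with nonzero degree, for example $M$ itself. Then $M'$ has a nontrivial rational triple Massey product. Hence $M'$ is not homotopy equivalent to a closed K\"ahler manifold, and it has no metric for which products of harmonic forms are harmonic.
\end{cor}

We phrase the computation in the language of the work of Cieliebak, H\'ajek and Volkov~\cite{CHV} on string topology. They express homotopy invariants as sums over graphs whose edges carry a \emph{special propagator}. Degree counts remove most graphs, and the remaining trees are transported to a smaller model along maps that intertwine the propagators. In our situation a single tree with one interior edge remains. We transport it from $M$ to the flat torus $T$, then to a $4$-torus, and finally to a function of one variable, where the propagator is the first Bernoulli function.

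\begin{rem}
The value of this tree is a linking number between singular strata of $T/\Gamma$. The idea of producing a Massey product from linked singular strata is due to Mart\'in-Merch\'an and underlies Theorem~\ref{thm:MM}. Nonformal resolutions of orbifolds appear earlier in the symplectic setting~\cite{FM}. What is new here is a $\Spin(7)$ orbifold in which linked strata coexist with resolvable singular points, together with a resolution that retains the linking. For the existence of the metric we rely on Joyce's theorems, which are recalled in \S\ref{ss:joyce}.
\end{rem}

\section{Propagators and Massey products}

\subsection{Triple products without indeterminacy}

Let $X$ be a space, and fix a commutative coefficient ring. Consider classes $a,b,c\in H^2(X)$ with $ab=bc=0$. Choose cocycles representing them, denoted by the same letters. The \emph{Massey product} $\la a,b,c\ra\subset H^5(X)$ is the set of classes $[\gamma c-a\gamma']$ with $\dd\gamma=ab$ and $\dd\gamma'=bc$. It is a coset of $aH^3(X)+H^3(X)c$. On a manifold and with real coefficients it can be computed from differential forms.

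Given $w\in H^3(X)$, we call $(a,b,c;w)$ \emph{admissible} if
\[
 ab=bc=0\quad\text{and}\quad aw=cw=0\qquad\text{in }H^*(X).
\]
The following way of removing the indeterminacy goes back to Taylor~\cite{Taylor}; see also~\cite{MSZ}.

\begin{lem}\label{lem:m}
If $(a,b,c;w)$ is admissible, then $\la a,b,c\ra\cdot w$ consists of a single class
\[
 \fm(a,b,c;w)\in H^8(X).
\]
This class is natural under continuous maps and changes of coefficients. If it is nonzero, then $\la a,b,c\ra$ is nontrivial.
\end{lem}

\begin{proof}
Multiplication by $w$ annihilates $aH^3(X)+H^3(X)c$. A continuous map or a change of coefficients sends $\la a,b,c\ra$ into the Massey product of the image classes. The last assertion is clear.
\end{proof}

\subsection{Special propagators on flat tori}

Let $T$ be a flat torus. We equip $\Omega^*(T)$ with the pairing $\la\alpha,\beta\ra=\int_T\alpha\wedge\beta$ and the harmonic projection $\pi$, which averages a form over all translations. The Hodge decomposition determines the operator $P=-\dd^*\Delta^{-1}(\mathrm{id}-\pi)$. It is a special propagator in the sense of~\cite{CHV}; in particular,
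\[
 \dd P+P\dd=\pi-\mathrm{id},\qquad P^2=0,\qquad P\pi=\pi P=0.
\]
For a closed form $\beta$, the form $P\beta$ is the unique coexact form with
\begin{equation}\label{eq:char}
 \dd P\beta=\pi\beta-\beta.
\end{equation}

{\bf Reduction to one tree. }
Each of the two primitives in a Massey product corresponds to a planar tree with one interior edge. In the next lemma one of these trees vanishes, and the other is evaluated on $T$.

\begin{lem}\label{lem:tree}
Let $p\colon Z\to T$ be a smooth map of degree $1$ from a closed connected $8$-manifold to a flat $8$-torus. Suppose that closed forms $a,b,c\in\Omega^2(Z)$ and $w\in\Omega^3(Z)$ satisfy
\[
 b\wedge c=0,\qquad a\wedge w=0,\qquad a\wedge b=-p^*\kappa,\qquad c\wedge w=-p^*\nu
\]
with exact forms $\kappa,\nu$ on $T$. Then their classes are admissible and
\[
 \fm(a,b,c;w)=-\la P\kappa,\nu\ra.
\]
\end{lem}

\begin{proof}
Admissibility is clear. By~\eqref{eq:char} we can take $\gamma=p^*P\kappa$ and $\gamma'=0$. Then $\fm(a,b,c;w)=\int_Z\gamma\wedge c\wedge w=-\int_Zp^*(P\kappa\wedge\nu)$.
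\end{proof}

{\bf Functoriality. }
The propagator is compatible with passing to a quotient torus.

\begin{lem}\label{lem:funct}
Let $q\colon T\to T'$ be an affine Riemannian submersion of flat tori, for example an isometry. Then $Pq^*\beta=q^*P\beta$ for every closed form $\beta$ on $T'$.
\end{lem}

\begin{proof}
Locally $q$ is an orthogonal projection of Euclidean spaces, so $q^*$ commutes with $\dd$ and $\dd^*$. It also commutes with averaging. Thus $q^*P\beta$ is coexact and satisfies~\eqref{eq:char} for $q^*\beta$.
\end{proof}

We write $\{s\}\in[0,1)$ for the fractional part of $s$.

\begin{lem}\label{lem:bernoulli}
On $\R^4/\Z^4$ with coordinates $(v_1,v_2,v_3,t)$, put $\dd v=\dd v_1\wedge\dd v_2\wedge\dd v_3$. Let $\delta=u\,\dd v\wedge\dd t$ have integral $1$. Suppose that $u$ is invariant under $t\mapsto2\varepsilon-t$ and supported in $|t-\varepsilon|<r$. If $s\in\R/\Z$ has distance at least $r$ from $\varepsilon$, then
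\[
 \int_{t=s}P\delta=\tfrac12-\{s-\varepsilon\},
\]
where the slice is oriented by $\dd v$.
\end{lem}

\begin{proof}
Translations in $v$ commute with $P$ and preserve the integral over the slice. So we may replace $\delta$ by its average $f(t)\,\dd v\wedge\dd t$. Let $B$ be the function on $\R/\Z$ with $B'=f-1$ and mean zero. The form $B(t)\,\dd v$ is coclosed with average zero, hence coexact, and its differential is $(1-f)\,\dd v\wedge\dd t=\pi\delta-\delta$. Therefore $P\delta=B(t)\,\dd v$. Since $f$ is even about $\varepsilon$, the function $B$ is odd about $\varepsilon$, so $B(\varepsilon+\frac12)=0$. Finally, $B'=-1$ where $|t-\varepsilon|\ge r$.
\end{proof}

\section{The flat orbifold}

\subsection{The group}

From now on $\Lambda=\Z^4\oplus iD_4$ and $T=\C^4/\Lambda$. We write $z_j=x_j+iy_j$. On $T$, each $z_j$ is well defined modulo $\Z[i]$, and $\sum_jy_j$ is well defined modulo $2$. Equations between coordinates are understood in this sense. The forms
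\[
 \omega=\sum_j\dd x_j\wedge\dd y_j,\qquad
 \Theta=i\,\dd z_1\wedge\dd z_2\wedge\dd z_3\wedge\dd z_4,\qquad
 \Phi=\tfrac12\omega^2+\mathrm{Re}\,\Theta
\]
define a flat $\SU(4)$ structure $(\omega,\Theta)$ and a flat $\Spin(7)$ structure $\Phi$.

Let $G\subset\SU(4)$ be the group of diagonal matrices with entries $\pm1$. It consists of $1$, $-1$ and the six elements $g_{jk}$ which negate $z_j$ and $z_k$. It preserves $\Lambda$. The map $\rho$ in~\eqref{eq:rho} is an involution of $T$ with $\rho^*\omega=-\omega$ and $\rho^*\Theta=\overline\Theta$, so it preserves $\Phi$. Let $\tau$ be the transposition of the indices $1$ and $2$. Since $(1-g)\frac i2(1,1,1,1)\in\Lambda$ for all $g\in G$, we have
\[
 \rho\,g_{jk}\,\rho=g_{\tau(j)\tau(k)}\quad\text{on }T.
\]
Hence $\Gamma=G\rtimes\la\rho\ra$ is a group of $16$ automorphisms of $(T,\Phi)$.

\begin{lem}\label{lem:gen}
The group $\widetilde\Gamma$ of all lifts of elements of $\Gamma$ to $\C^4$ is generated by involutions with $4$-dimensional fixed sets.
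\end{lem}

\begin{proof}
The elements $g_{jk}$ and $\rho$ are such involutions. So is $z\mapsto g_{jk}z+\lambda$ for each $\lambda\in\Lambda$ in the $(z_j,z_k)$-plane. These vectors $\lambda$ generate $\Lambda$.
\end{proof}

\subsection{The singular set}

{\bf Complex sheets. }
The lattice $\Lambda$ surjects onto $\Z[i]^2$ under each projection $(z_j,z_k)$. So the map
\[
 q_{jk}=(z_j,z_k)\colon T\longrightarrow\C^2/\Z[i]^2
\]
is a Riemannian submersion whose fibres are connected $4$-tori. A point is fixed by $g_{jk}$ if and only if $2x_j,2x_k,2y_j,2y_k$ are integers and $2y_j+2y_k$ is even. Thus $\Fix(g_{jk})$ consists of the eight fibres of $q_{jk}$ given by
\[
 x_j,x_k\in\{0,\tfrac12\},\qquad y_j=y_k=\varepsilon\in\{0,\tfrac12\}.
\]
We call them the \emph{sheets} of \emph{type} $\{j,k\}$ and \emph{height} $\varepsilon$. There are $48$ sheets in total.

\begin{lem}\label{lem:sheets}
(a) Every sheet $L$ is invariant under $G$, and $\rho L$ is a sheet disjoint from~$L$.

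(b) The stabilizer in $G$ of a point of $T$ is generated by the elements $g_{jk}$ that it contains.
\end{lem}

\begin{proof}
(a) Sign changes fix the $2$-torsion points of $\C^2/\Z[i]^2$. If $L$ has type $\{j,k\}$ and height $\varepsilon$, then $\rho L$ has type $\{\tau(j),\tau(k)\}$ and height $\frac12-\varepsilon$. The two types have an index $l$ in common, and $y_l$ takes different values on $L$ and $\rho L$.

(b) The only subgroup of $G$ not generated in this way is $\{\pm1\}$. At a fixed point of $-1$ all $2x_j$ and $2y_j$ are integers. Two of the four integers $2y_j$ have the same parity, so the point is also fixed by some $g_{jk}$.
\end{proof}

{\bf Real tori. }
Let $N\subset T$ be the image of the embedding of $\R^4/\Z^4$, with coordinates $(\xi,\eta,x_4,x_3)$, given by
\begin{equation}\label{eq:N}
 x_1=x_2=\xi,\qquad y_1=\tfrac12-\eta,\qquad y_2=\eta,\qquad y_3=y_4=\tfrac14.
\end{equation}

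\begin{lem}\label{lem:real}
The union of the fixed sets of the elements of $\Gamma\setminus G$ is the disjoint union of the eight tori $gN$, $g\in G$. It meets no sheet. The stabilizer of $N$ in $\Gamma$ is $\{1,\rho\}$.
\end{lem}

\begin{proof}
If $g\in G$ negates $z_l$ with $l\in\{3,4\}$, then $g\rho$ shifts $y_l$ by $\frac12$ and has no fixed point. This leaves $\rho$ and its conjugate $g_{12}\rho=g_{13}\rho g_{13}$. From~\eqref{eq:rho} we read off
\[
 \Fix(\rho)=\bigl\{x_1=x_2,\quad y_1+y_2\in\tfrac12+\Z,\quad y_3=y_4\in\{\tfrac14,\tfrac34\}\bigr\}.
\]
On every sheet, one of $2y_3$, $2y_4$ and $y_1+y_2$ is an integer. So $\Fix(\rho)$ meets no sheet, and neither does $\Fix(g_{12}\rho)$. These two sets are disjoint, because a common point would be fixed by $g_{12}$.

The map $(x_1-x_2,y_3,y_4,\sum_j y_j)\colon T\to(\R/\Z)^3\times\R/2\Z$ has connected fibres, since $\Lambda$ surjects onto $\Z^3\times2\Z$. The set $\Fix(\rho)$ is a union of four of these fibres, one of which is $N$. So there are eight components altogether.

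An element of $G$ that negates $z_3$ or $z_4$ changes the value of $y_3$ or $y_4$ on $N$. The element $g_{12}$ changes $\sum_jy_j$ by an odd integer. Hence the eight components $gN$ are distinct.
\end{proof}

\section{The topological construction}

\subsection{A blow-up of the torus}

We single out two sheets and their images under $\rho$:
\begin{align*}
 L_1&=\{z_2=0,\ z_4=0\},& \rho L_1&=\{z_1=\tfrac i2,\ z_4=\tfrac i2\},\\
 L_2&=\{z_1=0,\ z_4=\tfrac12\},& \rho L_2&=\{z_2=\tfrac i2,\ z_4=\tfrac12+\tfrac i2\}.
\end{align*}
They are pairwise disjoint, since $z_4$ takes four different values on them. Together with the tori $gN$ they form a $\Gamma$-invariant family of twelve disjoint flat $4$-tori $F$. These have disjoint tubular neighbourhoods $F\times D$, where $D$ is a ball of radius $r<\frac14$ in the normal space.

The normal space of a sheet is a copy of $\C^2$. The tangent plane of $N$ is special Lagrangian and hence a Cayley plane. Its pointwise stabilizer in $\Spin(7)$ is a group $\SU(2)$ acting in the standard way on the normal space. We fix an identification of this normal space with $\C^2$ accordingly, and transport it to $gN$ by $g$. Replacing each $F\times D$ by $F\times\widetilde D$, where $\widetilde D$ is the complex blow-up of $D$ at the origin, we obtain a closed manifold and a smooth map of degree $1$,
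\[
 p\colon Z\longrightarrow T.
\]
The action of $\Gamma$ lifts to $Z$. The group $H^*(Z;\Z)$ is the direct sum of $H^*(T;\Z)$ and the groups $H^{*-2}(F;\Z)$, so it is torsion free.

{\bf Exceptional forms. }
Let $\psi$ be the pullback to $D\setminus\{0\}$ of the $\mathrm U(2)$-invariant connection form on the Hopf bundle $S^3\to\C P^1$ with fibre integral $1$. Let $\chi$ be a radial cutoff function equal to $1$ near $0$. Then $e=\dd(\chi\psi)$ extends to a closed, compactly supported, $\mathrm U(2)$-invariant form on $\widetilde D$. It has integral $1$ over the exceptional sphere and represents an integral class. Moreover,
\[
 e\wedge e=\dd(\chi^2)\wedge\psi\wedge\dd\psi=-\delta,
\]
where $\delta$ is a rotation invariant $4$-form of integral $1$ with compact support in $D\setminus\{0\}$. Pulling back to the tubular neighbourhoods and extending by zero, we get closed forms $e_F$ on $Z$ and Thom forms $\delta_F$ on $T$ with
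\begin{equation}\label{eq:square}
 e_F\wedge e_F=-p^*\delta_F.
\end{equation}
For each of the four sheets $L$, the forms $e_L$ and $\delta_L$ are $G$-invariant, and $\rho^*\delta_L=\delta_{\rho L}$. Since $\rho$ acts on $N\times D$ as $(\mathrm{id},-\mathrm{id})$, we also have $\rho^*e_N=e_N$.

\subsection{Evaluation of the tree}

Put $u_l=e_{L_l}+\rho^*e_{L_l}$ for $l=1,2$, and define
\[
 a=u_1+u_2,\qquad b=u_1-u_2,\qquad
 c=\sum_{g\in G}g^*e_N,\qquad w=\sum_{g\in G}g^*(e_N\wedge p^*\dd x_3).
\]
These forms are closed and represent integral classes. They are $\Gamma$-invariant, because $\rho$ normalizes $G$ and preserves $e_N$ and $\dd x_3$.

\begin{prop}\label{prop:Z}
The classes of $a,b,c,w$ in $H^*(Z;\Z)$ are $\Gamma$-invariant and admissible, and $\fm(a,b,c;w)=\pm8$.
\end{prop}

\begin{proof}
As $H^*(Z;\Z)$ is torsion free, it suffices to work over $\R$. The supports of $a,b$ are disjoint from those of $c,w$, so $b\wedge c=0$ and $a\wedge w=0$. By~\eqref{eq:square} we have $a\wedge b=-p^*\kappa$ and $c\wedge w=-p^*\nu$ with
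\[
 \kappa=\delta_{L_1}+\delta_{\rho L_1}-\delta_{L_2}-\delta_{\rho L_2},\qquad
 \nu=\sum_{g\in G}g^*(\delta_N\wedge\dd x_3).
\]
The form $\kappa$ is exact, because $\rho L_2$ is a translate of $L_1$ and $\rho L_1$ is a translate of $L_2$. The form $\nu$ is exact, because it is invariant under $-1\in G$, which acts as $-1$ on $H^5(T;\R)$. So Lemma~\ref{lem:tree} applies.

By Lemma~\ref{lem:funct}, the form $P\kappa$ is $G$-invariant. It is closed on $N\times D$, where $\kappa$ vanishes. Since $\delta_N$ is a Thom form, we obtain
\begin{equation}\label{eq:eight}
 \fm(a,b,c;w)=-8\la P\kappa,\delta_N\wedge\dd x_3\ra=\pm8\int_NP\kappa\wedge\dd x_3.
\end{equation}
We orient $N$ by $\dd\xi\wedge\dd\eta\wedge\dd x_4\wedge\dd x_3$ and treat the four terms of $\kappa$ separately.

Let $L$ be one of the four sheets, of type $\{j,4\}$ with $j\in\{1,2\}$ and of height $\varepsilon$. Then $\delta_L=q_{j4}^*\delta$, where $\delta$ is a bump form on $\C^2/\Z[i]^2$ centred at a point with $y_4=\varepsilon$. Lemma~\ref{lem:funct} gives $P\delta_L=q_{j4}^*P\delta$. By~\eqref{eq:N}, the map $q_{j4}$ fibres $N$ over the slice $y_4=\frac14$, and the fibres are the $x_3$-circles. In the coordinates $(x_j,y_j,x_4)$ of the slice it is given by $(\xi,\eta,x_4)$ for $j=2$, and by $(\xi,\frac12-\eta,x_4)$ for $j=1$. Hence Lemma~\ref{lem:bernoulli} yields
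\[
 \int_NP\delta_L\wedge\dd x_3=(-1)^j\int_{y_4=1/4}P\delta=(-1)^j\bigl(\tfrac12-\{\tfrac14-\varepsilon\}\bigr).
\]
The four values are as follows:
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|cccc}
 L&L_1&\rho L_1&L_2&\rho L_2\\ \hline
 (j,\varepsilon)&(2,0)&(1,\frac12)&(1,0)&(2,\frac12)\\
 \int_NP\delta_L\wedge\dd x_3&\frac14&\frac14&-\frac14&-\frac14
\end{array}
\]
Therefore $\int_NP\kappa\wedge\dd x_3=1$, and~\eqref{eq:eight} gives the result.
\end{proof}

\begin{rem}
For any sheet $L$, the $3$-form $P\delta_L$ is pulled back from the normal $4$-torus of $L$. If the tangent planes of $L$ and $N$ meet in dimension at least $2$, then the image of $N$ in that torus has dimension at most $2$, so $P\delta_L$ restricts to zero on $N$ for degree reasons. This happens for the types $\{1,2\}$ and $\{3,4\}$, which are those for which $g_{jk}$ commutes with $\rho$. It is the reason for letting $\rho$ exchange two coordinates.
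\end{rem}

\section{The analytic construction}

\subsection{Joyce's theorems}\label{ss:joyce}

We use three results from~\cite{Joyce}. They involve \emph{quasi-asymptotically locally Euclidean} (QALE) metrics on resolutions of $\C^m/A$ for a finite group $A$. At infinity, along the fixed space of each subgroup, such a metric approaches at a prescribed rate the product of a flat metric and a QALE metric on the resolution of the normal cone. We refer to~\cite[Chapter 9]{Joyce} for the rates. They play no role below, because the metrics that we write down are equal to these products.

\begin{thm}[{\cite[Theorem 9.3.3]{Joyce}}]\label{thm:QALE}
Let $A\subset\SU(m)$ be finite and let $Y$ be a crepant resolution of $\C^m/A$. Every K\"ahler class on $Y$ which contains a QALE K\"ahler metric contains a unique Ricci-flat QALE K\"ahler metric.
\end{thm}

For $m\le4$ such a metric makes $\C^{4-m}\times Y$ a QALE $\Spin(7)$ manifold, with Cayley form $\frac12\omega^2+\mathrm{Re}\,\Theta$; see~\cite[\S\S13.1--13.2]{Joyce}.

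Consider now a finite group $\Gamma$ of automorphisms of a flat $\Spin(7)$ torus $T$. A \emph{stratum} $F$ is a component of the fixed set of a subgroup. Let $A_F$ be its pointwise stabilizer, $V_F$ its tangent space, and $W_F$ its normal space. \emph{Resolution data} (R-data in~\cite{Joyce}) assign to each stratum a resolution $Y_F\to W_F/A_F$ and a torsion-free QALE $\Spin(7)$ structure on $V_F\times Y_F$, subject to two conditions:
\begin{enumerate}[(R1)]
\item If $F\subset F'$, then the local model and the asymptotic structure of $V_F\times Y_F$ along $V_{F'}$ are those of $V_{F'}\times Y_{F'}$, consistently for chains of strata.
\item The linear parts of the elements $\gamma\in\Gamma$ lift to isomorphisms $V_F\times Y_F\to V_{\gamma F}\times Y_{\gamma F}$ of $\Spin(7)$ manifolds, compatibly with composition and with~(R1).
\end{enumerate}

\begin{thm}[{\cite[\S\S13.3--13.6]{Joyce}}]\label{thm:glue}
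Given resolution data, the closed manifold obtained from $T/\Gamma$ by inserting the resolutions $Y_F$ admits a torsion-free $\Spin(7)$ structure.
\end{thm}

\begin{thm}[{\cite[Theorem 10.6.1]{Joyce}}]\label{thm:hol}
The holonomy group of a torsion-free $\Spin(7)$ structure on a closed simply connected $8$-manifold is one of $\Spin(7)$, $\SU(4)$, $\Sp(2)$ and $\SU(2)\times\SU(2)$.
\end{thm}

\subsection{Local models}

We return to our orbifold. By Lemma~\ref{lem:real}, its strata are the tori $gN$ and the strata of the action of $G$. We begin with the latter.

By Lemma~\ref{lem:sheets}(a), the sheets form $24$ pairs $\{L,\rho L\}$. We order these pairs, \emph{starting with those of $L_1$ and $L_2$}. Let $F$ be a stratum of $G$, and let $J$ be the set of indices of the coordinates negated by some element of $A=A_F$. Then $W_F=\C^J$. Each $g_{jk}\in A$ determines a sheet containing $F$. These sheets belong to different pairs, so the elements $g_{jk}\in A$ inherit a total order.

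{\bf Toric resolutions. }
Denote the standard basis of $\R^J$ by $(v_j)$ and put $v_{jk}=\frac12(v_j+v_k)$. By Lemma~\ref{lem:sheets}(b), the quotient $\C^J/A$ is the toric variety of the positive orthant for the lattice
\[
 \Lambda_A=\Z^J+\sum_{g_{jk}\in A}\Z v_{jk}.
\]
We perform star subdivisions of the orthant at the vectors $v_{jk}$, $g_{jk}\in A$, in the given order. Let $Y_F$ be the toric variety of the resulting fan.

\begin{lem}\label{lem:toric}
The map $Y_F\to\C^J/A$ is a crepant resolution.
\end{lem}

\begin{proof}
All ray generators have coordinate sum $1$, so only smoothness needs proof. If $|J|=2$, then $Y_F=T^*\C P^1$. If $|J|=4$ and $A\ne G$, then $Y_F$ is the product of two copies of $T^*\C P^1$. If $|J|=3$, then the fan is the cone over a triangulation of a lattice triangle which uses all its lattice points. Such a triangulation is unimodular.

It remains to treat $A=G$. The first subdivision, at $v_{jk}$, produces two cones. They are spanned by $v_{jk}$ and the facets of the orthant opposite to $v_j$ and $v_k$, respectively. All later subdivisions are centred in these two facets, and each facet is subdivided as in the case $|J|=3$. The $j$-th coordinate maps $\Lambda_G$ onto $\frac12\Z$ and takes the value $\frac12$ on $v_{jk}$, and likewise for $k$. So the join of $v_{jk}$ with a unimodular cone of either facet is unimodular.
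\end{proof}

If $F\subset F'$, then the fan of $Y_F$ restricts on the corresponding face to the fan of $Y_{F'}$. So these local resolutions fit together to a crepant resolution $Y\to T/G$. Since the order is $\rho$-invariant, $\rho$ lifts to an antiholomorphic involution of $Y$.

{\bf K\"ahler metrics. }
Assign weights $1>\lambda_1>\dots>\lambda_{24}>0$ to the pairs of sheets. For a stratum $F$, write $\lambda_{jk}$ for the weight of the sheet of type $\{j,k\}$ that contains $F$, and consider the polyhedron
\[
 \Delta_F=\{\mu\in\R^J\mid \mu_j\ge0\text{ for }j\in J,\quad \mu_j+\mu_k\ge\lambda_{jk}\text{ for }g_{jk}\in A_F\}.
\]
A sufficiently shallow truncation of the face $\mu_j=\mu_k=0$ changes the normal fan by the star subdivision at $v_{jk}$. We therefore choose each weight so small compared to the preceding ones that, for every $F$, the normal fan of $\Delta_F$ is the fan of $Y_F$.

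\begin{lem}\label{lem:kahler}
The manifolds $Y_F$ carry QALE K\"ahler metrics with the following properties. If $F\subset F'$, then the metric on $V_F\times Y_F$ agrees with that on $V_{F'}\times Y_{F'}$ over the set where $|z_j|^2+|z_k|^2>2$ for all $g_{jk}\in A_F\setminus A_{F'}$. Each $\gamma\in\Gamma$ induces an isometry $Y_F\to Y_{\gamma F}$.
\end{lem}

\begin{proof}
Fix a smooth function $h\ge0$ with $h(t)=1$ for $t\le1$ and $h(t)=0$ for $t\ge2$. For $0<\lambda<1$ define $\varphi_\lambda$ on $(\lambda,\infty)$ by
\[
 \varphi_\lambda''(t)=\frac{h(t)}{2(t-\lambda)},\qquad \varphi_\lambda(t)=0\text{ for }t\ge2.
\]
This function is convex and nonincreasing. On $\Delta_F$ consider the symplectic potential
\[
 S(\mu)=\sum_{j\in J}(\mu_j\log\mu_j-\mu_j)+\sum_{g_{jk}\in A_F}\varphi_{\lambda_{jk}}(\mu_j+\mu_k).
\]
The primitive affine functions defining the facets of $\Delta_F$ are $\ell=\mu_j$ and $\ell=\frac12(\mu_j+\mu_k-\lambda_{jk})$. The difference $S-\sum_\ell\ell\log\ell$ is smooth up to the boundary. The first sum in $S$ makes the Hessian of $S$ positive definite on the interior of every face, and it makes $S$ superlinear at infinity. By the criterion of Guillemin and Abreu~\cite{Guillemin,Abreu}, which is local on the polyhedron, $S$ defines a smooth torus invariant K\"ahler metric on $Y_F$. The complex coordinates are given by $\log|z_j|^2=\partial S/\partial\mu_j$, and the first sum alone gives the flat metric.

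Since $\varphi_\lambda'\le0$, we have $|z_j|^2\le\mu_j$. Hence the term of $S$ belonging to $g_{jk}$ vanishes wherever $|z_j|^2+|z_k|^2>2$. Omitting the terms with $g_{jk}\notin A_{F'}$ gives the potential of the product of $Y_{F'}$ with a flat factor. This proves the product property, and by induction on $A_F$ the QALE condition. Finally, $\Gamma$ acts by sign changes, permutations and conjugation of the coordinates, and it preserves the weights.
\end{proof}

\subsection{The manifold}

The quotient $Y/\la\rho\ra$ is singular only along one copy of $N$, with neighbourhood $N\times(D/\{\pm1\})$. We replace this neighbourhood by $N\times(\widetilde D/\{\pm1\})$, using the complex structure on $D$ from the definition of $Z$. The result is a closed smooth $8$-manifold $M$.

\begin{prop}\label{prop:M}
The manifold $M$ is simply connected and admits a torsion-free $\Spin(7)$ structure.
\end{prop}

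\begin{proof}
For each stratum $F$ of $G$, Theorem~\ref{thm:QALE} provides a Ricci-flat QALE metric on $Y_F$ in the class of the metric from Lemma~\ref{lem:kahler}. Its asymptotic metric along $V_{F'}$ is Ricci-flat, QALE, and lies in the class chosen for $Y_{F'}$. By uniqueness it is the Ricci-flat metric of $Y_{F'}$, which gives (R1).

Uniqueness also shows that the maps $Y_F\to Y_{\gamma F}$ are isometries of the Ricci-flat metrics. For $\gamma\in G$ they are holomorphic and preserve $(\omega,\Theta)$. For $\gamma\notin G$ they are antiholomorphic and pull back $(\omega,\Theta)$ to $(-\omega,\overline\Theta)$. In both cases the Cayley form is preserved, which gives (R2).

For the stratum $N$ we take the Eguchi--Hanson metric on the blow-up $T^*\C P^1$ of $\C^2/\{\pm1\}$, and we transport it to $gN$ by $g$. By Lemma~\ref{lem:real}, $N$ meets no other proper stratum and is preserved only by $A_N=\{1,\rho\}$. So there is nothing further to check for (R1) and (R2). Theorem~\ref{thm:glue} now gives the $\Spin(7)$ structure.

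Let $M^\circ\subset M$ be the quotient of the locus in $T$ on which $\Gamma$ acts freely. The fixed sets have codimension at least $4$, so $\pi_1(M^\circ)=\widetilde\Gamma$. The complement of $M^\circ$ in $M$ has codimension $2$, so $\widetilde\Gamma\to\pi_1(M)$ is onto. An involution in $\widetilde\Gamma$ with $4$-dimensional fixed set is represented by a loop in the link $S^3/\{\pm1\}$ of a generic point of that set. This loop is contractible in $T^*\C P^1$, hence in $M$. By Lemma~\ref{lem:gen}, the group $\pi_1(M)$ is trivial.
\end{proof}

\section{Comparison of the topological and analytic constructions}

The choice of the order on the sheets allows us to relate $M$ to $Z$.

\begin{lem}\label{lem:map}
The resolution $M\to T/\Gamma$ factors through a continuous map $f\colon M\to Z/\Gamma$ which is a homeomorphism over $M^\circ$.
\end{lem}

\begin{proof}
Over a neighbourhood of the image of $N$, both $M$ and $Z/\Gamma$ are equal to $N\times(\widetilde D/\{\pm1\})$. Elsewhere $\rho$ acts freely on $T/G$, and we compare the toric models at a stratum $F$ of $G$. At most one of the sheets $L_1,\rho L_1,L_2,\rho L_2$ contains $F$. If none does, then the local model of $Z/\Gamma$ is that of $T/\Gamma$. If one does, of type $\{j,k\}$, then the local model of $Z/\Gamma$ is $V_F$ times the toric variety of the star subdivision at $v_{jk}$. This subdivision is the first one in the construction of $Y_F$, so the fan of $Y_F$ refines it. The resulting local maps are the identity on $M^\circ$. Since $M^\circ$ is dense, they agree on overlaps.
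\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use coefficients in $\Z[\frac12]$. Since $|\Gamma|=16$, the quotient map $q\colon Z\to Z/\Gamma$ identifies $H^*(Z/\Gamma)$ with $H^*(Z)^\Gamma$. So the classes of Proposition~\ref{prop:Z} come from an admissible tuple on $Z/\Gamma$. Let $\fm_0\in H^8(Z/\Gamma)$ be its invariant. By Lemma~\ref{lem:m} we have $q^*\fm_0=\pm8$.

Collapsing the complement of a small ball in $M^\circ$ defines a class $o\in H^8(Z/\Gamma)$ with $q^*o=16$ and $f^*o=1$. As $q^*$ is injective, $\fm_0=\pm\frac12o$. Pulling back the tuple by $f$, we obtain an admissible tuple $(a,b,c;w)$ on $M$ with
\begin{equation}\label{eq:half}
 \fm(a,b,c;w)=\pm\tfrac12.
\end{equation}
This is a unit in $\Z[\frac12]$. By Lemma~\ref{lem:m}, the Massey product $\la a,b,c\ra$ is nontrivial over every field of characteristic different from $2$. In particular, $M$ is not formal.

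By Proposition~\ref{prop:M}, the manifold $M$ is simply connected and has a torsion-free $\Spin(7)$ structure. The last three groups in Theorem~\ref{thm:hol} are contained in $\mathrm U(4)$, so each of them would make $M$ K\"ahler, contrary to Theorem~\ref{thm:DGMS}. Hence the holonomy group is $\Spin(7)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
If $M'\to M$ has degree $d\ne0$, then by~\eqref{eq:half} the pulled back tuple has invariant $\pm d/2\ne0$ over $\Q$ and over $\R$. So $M'$ has a nontrivial Massey product and is not formal. Closed K\"ahler manifolds are formal by Theorem~\ref{thm:DGMS}. If products of harmonic forms are harmonic, then the harmonic forms are a quasi-isomorphic subalgebra with zero differential, which again implies formality.
\end{proof}

\end{document}
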